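\documentclass[prl,twocolumn]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\E}{\mathbb{E}}

\begin{document}
\title{A metallic phase at every kick strength in kicked rotors with L\'evy flights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The one parameter scaling theory predicts that a quantum chaotic
system is a metal if its classical diffusion is fast enough. We prove
this for kicked rotors with random kinetic phases whose long momentum
jumps are frequent and evenly spread. In particular, the 1$d$ rotor
with potential $\epsilon|q|^\alpha$, $\alpha<-16$, has almost surely
purely absolutely continuous spectrum for every $\epsilon\neq0$. No
semiclassical or weak disorder limit is taken. The same conclusion
holds for all $\alpha<0$ if the singularity lies on a sphere in
$d\ge17$. It also holds, at all energies and disorder strengths, for a
Lloyd chain with bounded non-random hopping. A Weierstrass kick shows
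that the diffusion exponent alone does not fix the universality class.
\end{abstract}

\maketitle

Classical chaos does not by itself make a quantum system metallic. The
Bohigas-Giannoni-Schmit conjecture \cite{bgs} associates chaos with
Wigner-Dyson (WD) statistics, yet in the kicked rotor interference
halts the classical diffusion and localizes the eigenstates
\cite{fgp}. Garc\'{\i}a-Garc\'{\i}a and Wang \cite{gw} proposed to
separate these behaviors by means of the scaling theory of
localization \cite{aalr}. If the momentum spreads as $p^2\sim t^\mu$ in
$d$ dimensions and the spectrum is not fractal, the dimensionless
conductance scales with the system size with exponent
$\gamma_{clas}=d-2/\mu$. They predicted a metal for $\gamma_{clas}>0$,
an insulator for $\gamma_{clas}<0$ and a transition in between. For the
1$d$ rotor with potential $\epsilon|q|^\alpha$ \cite{gw05} this means a
metal for $\alpha<0$. The evidence was numerical, together with
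perturbation theory for power-law random band matrices \cite{prbm}. A
sigma model for this rotor has since been analyzed to two loops, with
the same outcome \cite{cl}.

Rigorous results on the insulating side now reach all couplings in
several models \cite{sw,js,oai2}. On the metallic side, absolutely
continuous spectrum has been established for the Anderson model in
$d\ge3$ at weak disorder \cite{oai3}, and WD statistics in finite boxes
with vanishing disorder \cite{yy}. An absolutely continuous component
at large Bernoulli disorder has also been reported in high dimensions
\cite{lsz}. For L\'evy flights there are lower bounds on the
localization length of power-law band matrices with independent entries
\cite{fyy}.

These results do not apply to the singular rotor. Its hopping
amplitudes are not random, and for weak kicks it is a strongly
disordered system. Moreover, resonance counting \cite{anderson,levitov}
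is unreliable for non-random hopping, which can localize even when it
is not summable \cite{nkk}. Does the predicted metal exist? Does it
survive when the bare conductance is small? Is $\gamma_{clas}>0$ all
that is needed? In this paper we show, for random kinetic phases and
fast enough superdiffusion, that the answers are yes, yes and no. To
our knowledge this is the first proof of a metallic phase in the
singular rotor, at any kick strength.

{\it A criterion for the metallic class.-} We work in the momentum
basis $|x\rangle$, $x\in\mathbb Z^d$. A bounded function $f(q)$ on the
torus acts through its Fourier coefficients,
$\langle x|f|y\rangle=\hat f(x-y)$. We write
\[
\|f\|_2^2=\sum_n|\hat f(n)|^2,\qquad [f]=\sup_n|\hat f(n)|.
\]
The evolution operator over one period is
\begin{equation}
U=Dw,\qquad w=e^{-iV(q)},\qquad D|x\rangle=z_x|x\rangle .
\end{equation}
We use the standard random phase version of the rotor (see, e.g.,
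\cite{rqkr}), in which the kinetic phases $z_x$ are independent,
uniform on the unit circle and constant in time. Their average is
denoted by $\E$. Nothing else is random.

The criterion asks that a part $Y$ can be split off the kick which has
total probability at least $\delta$ but very small individual
amplitudes. The remainder $v=w-Y$ is a kick with absorption
$\lambda=1-|v|^2$.

{\it Theorem. Suppose that there are constants $C,\eta$ such that, for
every small $\delta>0$, some function $v$ with $|v|\le1$ satisfies
\begin{equation}\label{A}
\|Y\|_2^2\ge\delta,\qquad [Y]\le C\delta^\eta,\qquad |Y|^2\le\lambda .
\end{equation}
Suppose also that either $\eta>18$, or $\eta>9$ and
\begin{equation}\label{B}
|Y|\le C\lambda .
\end{equation}
Then almost surely the spectrum of $U$ is purely absolutely continuous
and fills the unit circle.}

Three comments clarify the statement. i) If the phases were redrawn at
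each kick, the momentum would perform a random walk with jump
probabilities $|\hat w(n)|^2$. For $|\hat w(n)|^2\sim|n|^{-d-s}$,
$0<s<2$, this is a L\'evy flight with $\mu=2/s$. Jumps longer than $R$
have probability $\delta\sim R^{-s}$ and amplitudes of order at most
$R^{-(d+s)/2}$. This corresponds to
\begin{equation}\label{eta}
\eta=\frac{d+s}{2s}=1+\frac{\gamma_{clas}}{2s}.
\end{equation}
ii) The hypothesis concerns only $\delta\to0$ and $C$ is arbitrary.
This is why the kick strength plays no role. iii) The scaling theory
suggests that $\eta>1$ should suffice. We do not reach that threshold,
and we make no claim about level statistics or about quadratic kinetic
phases.

The idea of the proof is that a wave which has made a jump of one
length scale makes a much longer one before it has had time to return.
Below, $C$ denotes constants that depend only on those in the theorem.
We put $\theta=1$ when (\ref{B}) is assumed and $\theta=2$ otherwise,
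so that $\eta>9\theta$.

{\it Expansion in the phases.-} Apply to a fixed vector a product of
$t$ factors $D$ and some bounded functions of $q$, or a finite sum of
such products. We say that the result has degree $t$. It has an
expansion
\[
\psi=\sum_m z^m\psi^m,\qquad z^m=\prod_x z_x^{m_x},
\]
where the integers $m_x\ge0$ add up to $t$ and the vectors $\psi^m$ are
not random. The monomials are orthonormal, so
$\E\langle\xi|\psi\rangle=\sum_m\langle\xi^m|\psi^m\rangle$.

Let $S(m)=\{x:m_x>0\}$, and let $e_x$ be the multi-index with a single
1 at $x$. A function of $q$ acts on each $\psi^m$ separately, whereas
\begin{equation}\label{fock}
(D\psi)^m_x=
\begin{cases}\psi^{m-e_x}_x,& x\in S(m),\\ 0,& x\notin S(m).\end{cases}
\end{equation}
Thus, in a vector of degree $t$ whose leftmost factor is $D$, each
coefficient lives on at most $t$ sites, however far the wave has
spread. This bookkeeping is the compressed oracle method of Zhandry
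\cite{zhandry}, which Tang and Wright \cite{tw} applied to random
diagonal unitaries. We draw two estimates from it. The first says that
a jump made with $Y$ is hard to undo.

{\it Lemma 1. Let $g=\langle\phi|U^nDY|\psi\rangle$ have total degree
$t$. Here $n\ge0$, $\phi$ is a fixed unit vector, and $\psi$ is either
a multiple of $|0\rangle$ or has leftmost factor $D$. Then}
\begin{equation}\label{L1}
\E|g|^2\le2t^2[Y]^2\,\E\|\psi\|^2 .
\end{equation}

To prove it write $g=\sum_{x,y}c_x\hat Y(x-y)\psi_y$, with
$c_x=\langle\phi|U^nD|x\rangle$. The truncations of this sum to large
boxes converge boundedly. Now $c_x$ is divisible by $z_x$, and $\psi_y$
is divisible by $z_y$ unless $y=0$. A given monomial therefore occurs
in $c_x\psi_y$ for at most $t(t+1)\le2t^2$ pairs $(x,y)$. We apply the
Cauchy-Schwarz inequality to each coefficient of $g$ and sum over
monomials. This gives
$\E|g|^2\le2t^2[Y]^2\sum_{x,y}\E|c_x\psi_y|^2$, and (\ref{L1}) follows
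from $\sum_x|c_x|^2=1$.

The second estimate says that, just after such a jump, the wave sees
only the mean value of any absorber.

{\it Lemma 2. Let $\psi$ and $\xi$ have degree $t\ge1$, with
$\|\psi\|\le1$ and $\|\xi\|\le2$, and let $\psi$ have leftmost factor
$D$. Let $Z(q)$ be bounded, and let $0\le\ell(q)\le1$ have mean
$\bar\ell$. Then}
\begin{equation}\label{L2}
\left|\E\langle D\xi|\ell|DZ\psi\rangle
-\bar\ell\,\E\langle\xi|Z\psi\rangle\right|
\le2t^{3/2}[Z]\,\bar\ell^{1/2}.
\end{equation}

Indeed, by (\ref{fock}) the first average equals
\[
\sum_M\sum_{x,y\in S(M)}\overline{\xi_y^{M-e_y}}\;\hat\ell(y-x)\,
(Z\psi^{M-e_x})_x ,
\]
where $M$ has degree $t+1$. The terms $x=y$ give
$\bar\ell\,\E\langle\xi|Z\psi\rangle$. By Cauchy-Schwarz the other
terms contribute at most $(\Sigma_1\Sigma_2)^{1/2}$, where $\Sigma_1$
sums the squared moduli of the first factor and $\Sigma_2$ those of the
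product of the other two. Given $M$ and $y$ there are at most $t$
choices of $x$, so $\Sigma_1\le t\,\E\|\xi\|^2\le4t$. In $\Sigma_2$ put
$m=M-e_x$. Since $y\ne x$ we have $y\in S(m)$, and so
\[
\Sigma_2\le\sum_m\sum_{y\in S(m)}\sum_x|\hat\ell(y-x)|^2|(Z\psi^m)_x|^2 .
\]
As $\psi^m$ lives on at most $t$ sites,
$|(Z\psi^m)_x|^2\le t[Z]^2\|\psi^m\|^2$. Finally
$\|\ell\|_2^2\le\bar\ell$. Hence $\Sigma_2\le t^2[Z]^2\bar\ell$, which
proves (\ref{L2}).

{\it From one scale to the next.-} Let $X$ be a polynomial in $D$ and
functions of $q$. The law of the phases is translation invariant, so we
may define
\[
\|X\|_2^2=\E\sum_x|\langle x|X|0\rangle|^2
=\E\sum_x|\langle0|X|x\rangle|^2 .
\]
The two expressions show that multiplying $X$ on either side by another
such polynomial, with operator norm at most $c$, increases $\|X\|_2$ by
at most a factor $c$.

Let $K=Dv$ be the evolution with absorption. From
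$K^\dagger K=1-\lambda$ we get
\begin{equation}\label{flux}
\sum_{j\ge0}K^{\dagger j}\lambda K^j\le1 .
\end{equation}
Transposition combined with the reflection $x\to-x$ reverses the order
of the factors in a product. It preserves the functions of $q$, the law
of $D$ and the norm $\|\cdot\|_2$. Hence, for any bounded $f(q)$,
\begin{equation}\label{rev}
\|K^tDf\|_2=\|fK^tD\|_2=\|fK^t\|_2 .
\end{equation}
These norms do not increase with $t$. Together with (\ref{flux}) this
gives
\begin{equation}\label{kac}
\|K^tD\lambda^{1/2}\|_2^2=\|\lambda^{1/2}K^t\|_2^2\le1/t ,
\end{equation}
an analogue of Kac's return time lemma \cite{kac}.

Now take two scales $\delta'\le\delta$, and mark by a prime all objects
that belong to $\delta'$. The operator $U^T-K^T$ collects the histories
with at least one jump $Y$ in $T$ steps. We show that they are later
removed by the much weaker absorber $\lambda'$.

{\it Lemma 3. If $L,T\ge1$ and $L^{5/2}\delta^\eta\delta'^{1/2}\le1$,
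then}
\begin{equation}\label{L3}
\|K'^L(U^T-K^T)\|_2^2\le C\left(\frac{T^\theta}{\delta'L}
+\frac{T^2}{L}\right).
\end{equation}

For the proof we apply Lemma 2 with
\[
\psi=K'^L|0\rangle,\quad \xi=(v'+v)\psi,\quad Z=v'-v,\quad\ell=\lambda'.
\]
Since $Z=Y-Y'$, Eq.~(\ref{A}) gives $[Z]\le C\delta^\eta$ and
$\bar\ell\ge\delta'$. The real parts of the two scalar products are
\begin{align*}
{\rm Re}\langle D\xi|\lambda'|DZ\psi\rangle
&=\|\lambda'^{1/2}K'\psi\|^2-\|\lambda'^{1/2}K\psi\|^2,\\
{\rm Re}\langle\xi|Z\psi\rangle
&=\|\lambda^{1/2}\psi\|^2-\|\lambda'^{1/2}\psi\|^2 .
\end{align*}
By (\ref{kac}), the averages of $\|\lambda'^{1/2}K'\psi\|^2$ and
$\|\lambda'^{1/2}\psi\|^2$ are at most $1/L$. Therefore
\[
\E\|\lambda^{1/2}\psi\|^2\le\frac1L+\frac1{\delta'L}
+\frac{CL^{3/2}\delta^\eta}{\delta'^{1/2}}\le\frac{C}{\delta'L}.
\]
By (\ref{rev}) this is the same as
\begin{equation}\label{esc}
\|K'^LD\lambda^{1/2}\|_2^2\le C/(\delta'L).
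\end{equation}

Next we telescope $U^T-K'^T$ and $K'^T-K^T$:
\[
U^T-K^T=\sum_{i+j=T-1}K'^iD\left\{Y'U^j+(Y-Y')K^j\right\},
\]
with $i,j\ge0$. Multiply on the left by $K'^L$. Since
$|Y'|\le\lambda'^{1/2}$, each of the $2T$ terms containing $Y'$ has
norm at most $L^{-1/2}$, by (\ref{kac}). Each of the $T$ terms
containing $Y$ has norm at most $C(\delta'L)^{-1/2}$, by (\ref{esc}).
This proves (\ref{L3}) for $\theta=2$.

If (\ref{B}) holds, then $Y=\lambda^{1/2}h\lambda^{1/2}$ with
$|h|\le C$. Applying Cauchy-Schwarz to the row $\langle0|$ gives
\[
\Big\|\sum_jA_jB_j\Big\|_2^2\le\sum_j\|A_j\|_2^2
\quad\mbox{if}\quad\sum_jB_j^\dagger B_j\le1 .
\]
By (\ref{flux}) we may take $B_j=\lambda^{1/2}K^j$ and
$A_j=K'^{L+T-1-j}D\lambda^{1/2}h$. The sum of the terms containing $Y$
then has squared norm at most $CT/(\delta'L)$. This proves (\ref{L3})
for $\theta=1$.

{\it Escape to infinity.-} We now iterate Lemma 3. Put
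$\kappa=2\eta/9$ and $\sigma=\kappa-2\theta>0$. For a small $\delta_0$
define
\[
\delta_{k+1}=\delta_0\delta_k^\kappa,\qquad T_0=1,\qquad
T_{k+1}=\lfloor\delta_k^{-2\kappa}\rfloor ,
\]
and $t_k=T_0+\dots+T_k$. Then $T_k\le(\delta_0/\delta_k)^2$,
$t_k\le2T_k$ and
\[
T_{k+1}^{5/2}\delta_k^\eta\delta_{k+1}^{1/2}\le\delta_0^{1/2}\le1 ,
\]
so Lemma 3 applies to consecutive scales.

Let $Y_k$ and $K_k$ belong to the scale $\delta_k$. Define
\[
X_{-1}=\|Y_0\|_2^{-1},\qquad X_k=(U^{T_k}-K_k^{T_k})X_{k-1}.
\]
The operator norm of $X_{k-1}$ is at most $2^k\delta_0^{-1/2}$. We have
$X_0|0\rangle=U\phi$, where
$\phi=\bar wY_0|0\rangle/\|Y_0\|_2$ is a non-random unit vector. Our
approximation to $U^t\phi$ is
\[
\chi_t=U^{t-t_k}X_k|0\rangle,\qquad t_k\le t<t_{k+1}.
\]
It obeys $\chi_{t+1}=U\chi_t$, except that at $t+1=t_{k+1}$ the vector
$\omega_k=K_{k+1}^{T_{k+1}}X_k|0\rangle$ is subtracted. Lemma 3 shows
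that little is lost:
\begin{align}
\E\|\omega_k\|^2&\le\frac{C4^k}{\delta_0}
\left(\frac{T_k^\theta}{\delta_{k+1}T_{k+1}}
+\frac{T_k^2}{T_{k+1}}\right)\nonumber\\
&\le C4^k\left(\delta_k^{\kappa-2\theta}+\delta_k^{2\kappa-4}\right)
\le C4^k\delta_k^\sigma .\label{drop}
\end{align}

The overlap $b_t=\langle\phi|\chi_t\rangle$ is also small. We insert
\[
U^{T_k}-K_k^{T_k}=\sum_{i+j=T_k-1}U^iDY_kK_k^j
\]
in $X_k$ and apply Lemma 1 to each of the $T_k$ terms. For
$t_k\le t<t_{k+1}$ we obtain
\begin{equation}\label{ret}
\E|b_t|^2\le\frac{C4^k}{\delta_0}T_k^2T_{k+1}^2\delta_k^{2\eta}
\le C4^k\delta_k^{5\kappa-4}.
\end{equation}
The sum over these $T_{k+1}$ values of $t$ is at most
$C4^k\delta_k^{3\kappa-4}\le C4^k\delta_k^\sigma$. Since
$\delta_k\le\delta_0^{2^k}$, both
\[
\varepsilon_1=\sum_{k\ge0}\left(\E\|\omega_k\|^2\right)^{1/2},\qquad
\varepsilon_2=\Big(\sum_{t\ge1}\E|b_t|^2\Big)^{1/2}
\]
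tend to zero with $\delta_0$. We fix $\delta_0$ so that
$2\varepsilon_1+\varepsilon_2\le1/2$.

We compare $\chi_t$ with the exact evolution monitored for a return to
$\phi$,
\[
\psi_1=U\phi,\qquad\psi_{t+1}=UQ\psi_t,\qquad
Q=1-|\phi\rangle\langle\phi| .
\]
With $\Delta_t=\psi_t-\chi_t$ we have $\Delta_1=0$ and
\[
\psi_{t+1}-U\chi_t=U(Q\Delta_t-b_t\phi).
\]
The two terms are orthogonal, so the squared norm of this vector is at
most $\|\Delta_t\|^2+|b_t|^2$. Induction on $t$ gives
$(\E\|\Delta_t\|^2)^{1/2}\le\varepsilon_1+\varepsilon_2$. On the other
hand $(\E\|\chi_t\|^2)^{1/2}\ge1-\varepsilon_1$. Hence
$\E\|\psi_t\|^2\ge1/4$ at all times. The first return amplitudes
$a_t=\langle\phi|\psi_t\rangle$ satisfy
$\|\psi_t\|^2=1-\sum_{j<t}|a_j|^2$, and we conclude that
\begin{equation}\label{trans}
\E\sum_{t\ge1}|a_t|^2\le3/4 .
\end{equation}

{\it From escape to the spectrum.-} We use the relation between
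monitored returns and spectral type of Ref.~\cite{gvww}. Let
$a(\zeta)=\sum_ta_t\zeta^t$ for $|\zeta|<1$. Decomposing each history
at its first return gives
\[
\langle\phi|(1-\zeta U)^{-1}|\phi\rangle=\frac1{1-a(\zeta)} .
\]
The Poisson integral of the spectral measure of $\phi$, evaluated at
$\bar\zeta$, is therefore $(1-|a|^2)/|1-a|^2$. Its radial limit is the
density of the absolutely continuous part. If this part vanishes, then
$|a|=1$ almost everywhere on the circle and $\sum_t|a_t|^2=1$. By
(\ref{trans}), $U$ thus has an absolutely continuous component with
positive probability. The same must be true of the spectral measure
$\nu_x$ of some state $|x\rangle$, and by translation invariance of
$\nu_0$.

It remains to exclude a singular part. From now on $a$ and $Q$ refer to
the state $|0\rangle$. Then $a(\zeta)=\zeta z_0F(\zeta)$, where
\begin{equation}\label{F}
F(\zeta)=\langle0|w(1-\zeta QDw)^{-1}|0\rangle
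\end{equation}
does not depend on $z_0$, and $|F|\le1$. Rotating $\zeta$ is the same
as rotating all the phases. Hence the radial limit $F(1)$ exists almost
surely, and the event $|F(1)|<1$ has positive probability.

Fix $y\neq0$, let $P$ project on the sites $0$ and $y$, and put
\[
\tau=Pw\{1-\zeta(1-P)Dw\}^{-1}P .
\]
This $2\times2$ matrix does not depend on $z_y$. It is a contraction.
In fact, if $\xi=\{1-\zeta(1-P)Dw\}^{-1}e$ with $e=Pe$, then $P\xi=e$
and $\|(1-P)\xi\|\le\|(1-P)w\xi\|$, so $\|Pw\xi\|\le\|e\|$. Its radial
limit at $\zeta=1$ therefore exists almost surely as well. The rank one
resolvent formula gives
\[
F(1)=\tau_{00}+\frac{\tau_{0y}z_y\tau_{y0}}{1-z_y\tau_{yy}}
\]
for all but at most one $z_y$. Such a function of $z_y$ has modulus one
either identically on the circle or at no more than two points. Up to a
null set, the event $|F(1)|<1$ thus depends on no single phase. By
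Kolmogorov's zero-one law it has probability one.

It follows that almost surely $|F|<1$ almost everywhere on the circle,
so the density $(1-|F|^2)/|1-\zeta z_0F|^2$ is positive almost
everywhere. Its average over $z_0$ equals 1. The absolutely continuous
part of $\nu_0$ then has mean mass 1, and so it has mass 1 almost
surely. The same holds for every $\nu_x$. This completes the proof of
the theorem.

The construction also controls transport. The estimate (\ref{ret})
remains valid with $\langle\phi|$ replaced by any $\langle x|$, and
since $\kappa>2$ it gives
$\E|\langle x|\chi_t\rangle|^2\le Ct^{-3/2}$. Up to an error of root
mean square norm $\varepsilon_1$, the state $U^t\phi$ is thus spread
over at least of order $t^{3/2}$ momenta. In 1$d$ this is faster than
ballistic.

{\it Examples.-} We now verify the criterion in specific models.
Constants may depend on the model. A bound $\|Y\|_2^2\ge c\delta$ with
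$c>0$ is enough, since $\delta$ can be rescaled.

{\it 1$d$ kicked rotor with a power-law singularity.-} Let
$V=\epsilon|q|^\alpha$ on $[-\pi,\pi)$, with $\alpha<0$ and
$\epsilon\ne0$. Take $v=0$ for $|q|<\delta$ and $v=w$ elsewhere. Then
$|Y|=\lambda$ is the indicator of $|q|<\delta$, so only $[Y]$ has to be
estimated.

We use van der Corput's lemma \cite{stein}: if $|\varphi''|\ge\Lambda$
on an interval, the integral of $he^{i\varphi}$ over it is bounded by
$C\Lambda^{-1/2}(\sup|h|+\int|h'|)$. On either side of the origin the
phase $V+nq$ has second derivative at least $c\delta^{\alpha-2}$ in
modulus, for every $n$. Hence
\begin{equation}\label{vdc}
[Y]\le C\delta^{1-\alpha/2}.
\end{equation}
This agrees with (\ref{eta}) for the classical L\'evy index
$s=1/(1-\alpha)$. The condition $\eta>9$ reads $\alpha<-16$. {\it For
these exponents the spectrum is almost surely purely absolutely
continuous at every $\epsilon\ne0$.} The potential may be changed at
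will outside any neighborhood of the singularity.

{\it Kicked rotor in $d$ dimensions.-} Let $d\ge2$, and let
$V=\epsilon(|q|-1)^\alpha$ for $1<|q|<2$, with $\alpha<0$ and
$\epsilon\ne0$. Elsewhere $V$ is arbitrary. Choose a smooth nonzero
function $0\le h\le1$ supported in $[1,2]$, and set
$Y=w\,h((|q|-1)/\delta)$. Then $\lambda=2h-h^2\ge|Y|$ and
$\|Y\|_2^2\ge c\delta$. With $\Lambda=\delta^\alpha$ and
$r=1+\delta u$,
\[
\hat Y(n)=c_d\,\delta\int_1^2h(u)\,e^{-i\epsilon\Lambda u^\alpha}\,
\Omega(r|n|)\,r^{d-1}du ,
\]
where $\Omega$ is the Fourier transform of the uniform measure on the
unit sphere.

If $\delta|n|\le c\Lambda$ with $c$ small, we write $\Omega$ as an
average of plane waves. The phase then has derivative of order
$\Lambda$, and integration by parts gives $O(\Lambda^{-N})$ for every
$N$. Otherwise we use \cite{stein}
\[
\Omega(\rho)=\rho^{-(d-1)/2}\sum_\pm A_\pm(\rho)e^{\pm i\rho},
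\]
where $A_\pm$ and $\rho A_\pm'$ are bounded for $\rho\ge1$. Van der
Corput's lemma yields
\[
[Y]\le C\delta\Lambda^{-1/2}(\delta/\Lambda)^{(d-1)/2}
=C\delta^{\{1+d(1-\alpha)\}/2}.
\]
The rotor is therefore a metal for every $\epsilon\neq0$ whenever
$d(1-\alpha)>17$. This covers $\alpha<-14/3$ in 3$d$, and all
$\alpha<0$ for $d\ge17$.

{\it General L\'evy tails.-} The theorem also gives a condition on the
jump probabilities alone. Suppose that, for some $0<r\le2$, all
$n\neq0$ and all large $R$,
\begin{equation}\label{tail}
|\hat w(n)|\le C|n|^{-r},\qquad\sum_{|n|>R}|\hat w(n)|^2\ge cR^{-s}.
\end{equation}
Define $u$ by $\hat u(n)=\hat w(n)e^{-|n|^2/R^2}$. It is an average of
translates of $w$, so $|u|\le1$. For $v=(w+u)/2$ we have $Y=(w-u)/2$
and
\begin{equation}\label{par}
\lambda=|Y|^2+(1-|u|^2)/2\ge|Y|^2 .
\end{equation}
Moreover $\|Y\|_2^2\ge cR^{-s}$ and $[Y]\le CR^{-r}$. Thus (\ref{A})
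holds with $\eta=r/s$, and $r>18s$ implies a metal. In $d\le3$ this
includes every kick for which $|\hat w(n)|^2$ is comparable to
$|n|^{-d-s}$ at large $n$ with $0<s<d/35$, whatever the phases of the
amplitudes.

{\it Lloyd model.-} Consider on $\mathbb Z$ the Hamiltonian
\[
{\cal H}=J(q)+\sum_xu_x|x\rangle\langle x|,\qquad J(q)=\cos(|q|^\alpha),
\]
with $\alpha<-16$. The $u_x$ are independent centered Cauchy variables
of any width $\Gamma>0$ \cite{lloyd}, and the hopping $J$ is bounded
and not random. We show that almost surely the spectrum is purely
absolutely continuous and fills the real line.

We use the mapping of Ref.~\cite{fgp} in reverse. Put
\[
z_x=\frac{u_x-i\Gamma}{u_x+i\Gamma},\qquad
w_E=\frac{J-E-i\Gamma}{J-E+i\Gamma}.
\]
The $z_x$ are uniform on the circle, and
\[
(1-D)({\cal H}-E)=(1-Dw_E)(J-E+i\Gamma).
\]
For ${\rm Im}\,E<0$ we have $\sup|w_E|<1$, and this identity gives
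\begin{equation}\label{G}
\langle0|({\cal H}-E)^{-1}|0\rangle
=\frac{(1-z_0)(1-F_E)}{2i\Gamma(1-z_0F_E)},
\end{equation}
where $F_E$ is (\ref{F}) with $w=w_E$ and $\zeta=1$.

For real $E$ we have $w_E=\Phi(|q|^\alpha)$, where $\Phi$ is smooth,
periodic, of modulus one and not constant. Its mean $\Phi_0$ therefore
has $|\Phi_0|<1$. Take $v=(w_E+\Phi_0)/2$ for $|q|<\delta$ and $v=w_E$
elsewhere. For $|q|<\delta$ we have $(1-|\Phi_0|)/2\le|Y|\le1$, and
(\ref{par}) holds with $u=\Phi_0$. Applying van der Corput's lemma to
each nonzero harmonic of $\Phi$ gives (\ref{vdc}). So (\ref{A}) and
(\ref{B}) hold, and the proof of the theorem gives $|F(1)|<1$ almost
surely.

The function $F_E$ is analytic and bounded by 1 in the lower half
plane. For almost every real $E$, the limit $F_{E-i0}$ therefore exists
almost surely. The coefficient of each $z^m$ in $F_E$ is a finite sum
of products of the $\hat w_E(n)$, which are continuous up to the real
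axis. By dominated convergence $F_{E-i0}$ and $F(1)$ have the same
coefficients, so they coincide almost surely.

The boundary value of (\ref{G}) is then analytic in $z_0$ on the closed
unit disk. Its average over all phases is
\[
\frac{1-\hat w_E(0)}{2i\Gamma}
=\int\frac{dq}{2\pi}\,\frac1{J(q)-E+i\Gamma}.
\]
The imaginary part is negative for every $E$ and integrates to $-\pi$.
Hence the absolutely continuous part of the spectral measure of
$|0\rangle$ has mean mass 1, and so mass 1 almost surely. By (\ref{G})
its density is positive wherever $|F_{E-i0}|<1$, that is, almost
everywhere. Translation invariance completes the argument.

{\it Weierstrass kick.-} Finally we show that the first bound in
(\ref{tail}) cannot be dropped. In 1$d$ take
\[
V=\epsilon\sum_{j\ge0}2^{-js/2}\cos(2^jq),\qquad0<s<1 .
\]
This potential has no derivative, so $\mu$ refers to the random walk of
comment i). For small $\epsilon\ne0$ the quantity
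\[
\sum_n|\hat w(n)|^2(1-\cos n\vartheta)
=\tfrac12\|w(\cdot+\vartheta)-w\|_2^2
\]
is comparable to $\epsilon^2\sum_j2^{-js}(1-\cos2^j\vartheta)$, and
hence to $\epsilon^2|\vartheta|^s$ for small $\vartheta$. So $\mu=2/s$,
and $\gamma_{clas}=1-s$ can be as close to its maximum as we like.

Nevertheless weak kicks give an insulator, by the fractional moment
method \cite{am,joye}. The functional $\sum_n|\hat f(n)|^{1/2}$ is
subadditive and submultiplicative, so
$\varrho=\sum_{n\neq0}|\hat w(n)|^{1/2}$ tends to zero with $\epsilon$.
For a finite set $B$ and $0<r<1$, let $G^B=(1-rU_B)^{-1}$, where $U_B$
is the restriction of $U$ to $B$. For $x\ne y$,
\[
G^B_{xy}=\sum_{y'\in B\setminus y}G^{B\setminus y}_{xy'}\,rz_{y'}\,
\hat w(y'-y)\,G^B_{yy}.
\]
Only the last factor depends on $z_y$. It has the form $1/(1-z_yc)$
with $|c|\le1$ and $c$ independent of $z_y$, so the average of
$|G^B_{yy}|^{1/2}$ over $z_y$ is at most a universal constant $C_0$. If
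$C_0\varrho\le1/2$, induction on the size of $B$ gives
$\sum_x\E|G^B_{xy}|^{1/2}\le2C_0$.

Let $B\to\mathbb Z$ and $r\to1$. By Fatou's lemma and rotation
invariance, almost surely
$\int|\zeta-\zeta'|^{-2}d\nu_0(\zeta')<\infty$ for almost every $\zeta$
on the circle. By the unitary Simon-Wolff criterion
\cite{simonwolff,combescure}, this implies that $\nu_0$ is pure point
for almost every $z_0$. The spectrum of $U$ is thus almost surely pure
point, although $\gamma_{clas}>0$.

To summarize, we have proved that the metallic class predicted in
Ref.~\cite{gw} exists in random phase rotors with classical
superdiffusion, and that it persists down to arbitrarily weak kicks.
Besides being frequent, the long jumps must be shared among many
momenta, a property that $\gamma_{clas}$ does not measure. The range
$-16\le\alpha<0$ of the 1$d$ rotor, which contains the negative
exponents studied numerically in Ref.~\cite{gw}, is not covered by our
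proof.

\begin{thebibliography}{99}
\bibitem{bgs} O. Bohigas, M. J. Giannoni, and C. Schmit, Phys. Rev.
Lett. {\bf 52}, 1 (1984).
\bibitem{fgp} S. Fishman, D. R. Grempel, and R. E. Prange, Phys. Rev.
Lett. {\bf 49}, 509 (1982).
\bibitem{gw} A. M. Garc\'{\i}a-Garc\'{\i}a and J. Wang, {\it
Universality in quantum chaos and the one parameter scaling theory},
arXiv:0707.3964.
\bibitem{aalr} E. Abrahams, P. W. Anderson, D. C. Licciardello, and
T. V. Ramakrishnan, Phys. Rev. Lett. {\bf 42}, 673 (1979).
\bibitem{gw05} A. M. Garc\'{\i}a-Garc\'{\i}a and J. Wang, Phys. Rev.
Lett. {\bf 94}, 244102 (2005).
\bibitem{prbm} A. D. Mirlin {\it et al.}, Phys. Rev. E {\bf 54}, 3221
(1996).
\bibitem{cl} W. Chen and Y. Liao, arXiv:2608.17649.
\bibitem{sw} Y. Shi and L. Wen, arXiv:2611.18320.
\bibitem{js} H. Jiang and Y. Shi, arXiv:2611.02724.
\bibitem{oai2} OpenAI, {\it Pure-point spectrum for the two-dimensional
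Anderson model at every positive disorder}, preprint (2026),
github.com/openai/math.
\bibitem{oai3} OpenAI, {\it Absolutely continuous spectrum for
weak-disorder Anderson models in dimensions at least three}, preprint
(2026), github.com/openai/math.
\bibitem{yy} F. Yang and J. Yin, arXiv:2612.36895.
\bibitem{lsz} Liu, Shi, and Zhang, as described in the introduction of
Ref.~\cite{yy}.
\bibitem{fyy} J. Fan, F. Yang, and J. Yin, arXiv:2604.12248.
\bibitem{anderson} P. W. Anderson, Phys. Rev. {\bf 109}, 1492 (1958).
\bibitem{levitov} L. S. Levitov, Phys. Rev. Lett. {\bf 64}, 547 (1990).
\bibitem{nkk} P. A. Nosov, I. M. Khaymovich, and V. E. Kravtsov, {\it
Correlation-induced localization}, arXiv:1810.01492.
\bibitem{rqkr} J. H\'ebraud {\it et al.}, arXiv:2603.01707.
\bibitem{zhandry} M. Zhandry, {\it How to record quantum queries, and
applications to quantum indifferentiability}, CRYPTO 2019.
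\bibitem{tw} E. Tang and J. Wright, arXiv:2507.23787.
\bibitem{kac} M. Kac, Bull. Amer. Math. Soc. {\bf 53}, 1002 (1947).
\bibitem{gvww} F. A. Gr\"unbaum, L. Vel\'azquez, A. H. Werner, and
R. F. Werner, Commun. Math. Phys. {\bf 320}, 543 (2013).
\bibitem{stein} E. M. Stein, {\it Harmonic Analysis} (Princeton
University Press, 1993), Chap. VIII.
\bibitem{lloyd} P. Lloyd, J. Phys. C {\bf 2}, 1717 (1969).
\bibitem{am} M. Aizenman and S. Molchanov, Commun. Math. Phys.
{\bf 157}, 245 (1993).
\bibitem{joye} A. Joye, Lett. Math. Phys. {\bf 72}, 51 (2005).
\bibitem{simonwolff} B. Simon and T. Wolff, Commun. Pure Appl. Math.
{\bf 39}, 75 (1986).
\bibitem{combescure} M. Combescure, J. Stat. Phys. {\bf 59}, 679
(1990).
\end{thebibliography}

\end{document}
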